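\documentclass{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,enumitem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\bs}{\overline{\sigma}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
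\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Poinc}{Poinc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Global Langlands in families]{Global Langlands in families for semisimple groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

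\begin{document}
\begin{abstract}
Let $G$ be a split semisimple group over a global function field whose characteristic $p$ is not too small for $G$, and let $\ell\neq p$ be an odd prime that is very good for $G$. Excursion operators attach $\ell$-adic parameters to cusp forms on $G$. We show that this correspondence holds in families around every unramified, geometrically irreducible mod-$\ell$ parameter. The ring of invariant functions on its deformation space, with ramification allowed at any finite set of places, is the algebra of excursion operators on integral automorphic forms. Every deformation has a Whittaker-normalized eigenform, and the unramified forms are a free module of rank one. No Taylor--Wiles hypothesis is needed.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Helm and Moss \cite{HM1} proved that Deligne--Langlands gamma factors vary algebraically in $\ell$-adic families. Their goal, reached in \cite{HM2}, was to upgrade the local Langlands correspondence for $GL_n$ to an isomorphism of rings with integral coefficients. On one side are the invariant functions on a moduli space of parameters, and on the other the endomorphisms of the Gelfand--Graev representation. The same is conjectured for every quasi-split group \cite{DHKM}.

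The global form of this question asks whether the functions on a moduli space of global parameters are exactly the operators on integral automorphic forms, and whether every family of parameters has an eigenform with Whittaker coefficient $1$. For $GL_n$ one can use Fourier expansions and converse theorems. For a general group neither is available, and the known results come from Taylor--Wiles patching, which requires a residual parameter with large image.

Our main result answers the global question for all split semisimple groups over a function field, around any unramified and geometrically irreducible residual parameter. The part played in \cite{HM2} by twisted gamma factors is played here by one value of one adjoint $L$-function.

\subsection{Statement of the main result}
Let $X$ be a smooth projective geometrically connected curve over $\FF_q$, with function field $K$ and adeles $\bA$. Let $G$ be a split semisimple group over $\FF_q$, with dual group $\hG$ over $\ZZ$ and dual Lie algebra $\hg$. We assume throughout that $p=\operatorname{char}K$ satisfies the conditions of \cite[\S\S14.4.1, D.1.1]{AGK1}, under which the results of \cite{GR} are proved. For given $G$ they exclude finitely many $p$.

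Fix a prime $\ell\ne p$ and a finite extension $E/\QQ_\ell$ containing $q^{1/2}$ and the $p$-th roots of unity, with integers $\cO$, valuation $\val$, and residue field $k$. For a finite set $S$ of places, put $\Gamma_S=\pi_1(X-S)$, and let $\overline\Gamma_S\subset W_S\subset\Gamma_S$ be the geometric fundamental group and the Weil group.

\begin{defn}\label{nonEis}
A continuous homomorphism $\bs:\Gamma_\emptyset\to\hG(k)$ is \emph{non-Eisenstein} if:
\begin{enumerate}[label=(\alph*)]
\item $\bs$ is geometrically irreducible: $\bs(\overline\Gamma_\emptyset)$ lies in no proper parabolic subgroup of $\hG_{\overline k}$;
\item $\hg_k$ has no nonzero invariants or coinvariants under $\overline\Gamma_\emptyset$;
\item the centralizer $C$ of $\bs$ in $\hG(\overline k)$ has order prime to $\ell$.
\end{enumerate}
\end{defn}
When $\ell$ is very good for $\hG$, conditions (b) and (c) follow from (a) (Lemma \ref{verygood}). Fix a non-Eisenstein $\bs$, and enlarge $E$ so that $C\subset \hG(k)$. Let $R_S$ be the universal deformation ring of $\bs$ as a representation of $\Gamma_S$, with no condition at $S$. The group $C$ acts on $R_S$.

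Let $\cM_S$ be the module of compactly supported $\cO$-valued functions on $G(K)\backslash G(\bA)$ that are unramified outside $S$ and transform by a depth zero Gelfand--Graev character at $S$ (see Section \ref{excursion}). Thus $\cM_\emptyset$ consists of the finitely supported functions on $\Bun_G(\FF_q)$. There is a Poincar\'e series $P_S\in\cM_S$ and a Whittaker coefficient $\lambda:\cM_S\to\cO$. The parameter $\bs$ defines a maximal ideal $\fm$ of the algebra of excursion operators, and the localization $\cM_{S,\fm}$ is a direct summand of $\cM_S$. We write $P_{S,\fm}$ for the component of $P_S$ in this summand, and $\TT_S$ for the algebra of excursion operators on it.

\begin{thm}\label{mainthm}
Let $\bs$ be non-Eisenstein, and suppose that $\cM_{\emptyset,\fm}\ne0$. Let $S$ be any finite set of places.
\begin{enumerate}
\item $R_S$ is a finite flat complete intersection over $\cO$, and $R_S^C\cong\TT_S$.
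\item The pairing $(t,t')\mapsto\lambda(tt'P_{S,\fm})$ on $\TT_S$ is perfect, and $P_{S,\fm}$ generates a free $\TT_S$-direct summand of $\cM_{S,\fm}$.
\item $\cM_{\emptyset,\fm}$ is free of rank one over $R_\emptyset^C$, with generator $P_{\emptyset,\fm}$.
\item Let $\Lambda$ be a complete Noetherian local $\cO$-algebra with residue field $k$, and let $\sigma:\Gamma_S\to\hG(\Lambda)$ lift $\bs$. There is an eigenform $\phi\in\cM_S\otimes_\cO\Lambda$ with parameter $\sigma$ and $\lambda(\phi)=1$. It is unique if $S=\emptyset$.
\end{enumerate}
If $\ell$ is odd and very good for $\hG$, then $\cM_{\emptyset,\fm}\neq0$ automatically, so (1)--(4) hold for every geometrically irreducible $\bs:\Gamma_\emptyset\to\hG(k)$.
\end{thm}

The theorem does not cover residual parameters that are ramified or geometrically reducible. For $S\ne\emptyset$ we do not prove that the summand in (2) is all of $\cM_{S,\fm}$.

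\subsection{Relationship to previous work}
The closest result is the automorphy lifting theorem of B\"ockle, Harris, Khare and Thorne \cite{BHKT}, which follows work of de Jong \cite{dJ} and B\"ockle--Khare \cite{BK} on general linear groups. It treats everywhere unramified lifts by patching. It assumes that $\ell$ is prime to the order of the Weyl group and that the residual image is ``$\hG$-abundant.'' Abundance requires trivial centralizer in the adjoint group, the vanishing of certain groups $H^1$ of the image, and a supply of regular semisimple elements. For geometrically irreducible $\bs$, Theorem \ref{mainthm} removes these hypotheses, allows ramified lifts, and identifies the module of unramified forms together with a generator.

Our main input is the geometric Langlands theorem with $\Ql$-coefficients, as established in the preprints \cite{AGK1,AGK2,GR}; see Theorem \ref{GLC}. Using it, Gaitsgory, V.~Lafforgue and Raskin \cite{GLR} showed that the Poincar\'e series generates the tempered unramified functions over $\Ql$. Part (3) is an integral form of this statement. Only the last assertion of Theorem \ref{mainthm} uses the full support theorem of the preprint \cite{OAI} and Gaitsgory's proof of de Jong's conjecture \cite{Ga}.

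Several ideas in the proof are borrowed. Comparing a congruence ideal and a cotangent space through an adjoint $L$-value is the idea of Wiles \cite{Wi}. The linear form $t\mapsto\lambda(tP_{S,\fm})$ is a global counterpart of the form $\theta$ of \cite{HM1,HM2}, and Li and Shotton \cite{LS} used such forms to compute the endomorphisms of Gelfand--Graev representations of finite groups. Proposition \ref{levelone} is a case of the formula conjectured by Lapid and Mao \cite{LM}. We prove it by the expected geometric argument (cf.\ \cite{BZSV}) and claim no novelty for it. The point here is that the denominator in this formula is a lower bound for congruences at every level. This replaces both patching and Ihara's lemma.

\subsection{Applications}
The first application is a mod-$\ell$ Langlands correspondence with multiplicity one.

\begin{cor}\label{modl}
Let $\ell$ be odd and very good for $\hG$, and let $\bs:\pi_1(X)\to\hG(\overline\FF_\ell)$ be continuous and geometrically irreducible. The finitely supported eigenfunctions $\Bun_G(\FF_q)\to\overline\FF_\ell$ with parameter $\bs$ form a line, and $\lambda$ is nonzero on this line.
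\end{cor}

The second passes from unramified parameters to ramified ones. Write $L^S(1,\ad\sigma)$ for the adjoint $L$-value without its Euler factors at $S$, and $e_\sigma$ for the projection onto the forms with parameter $\sigma$.

\begin{cor}\label{ramified}
Under the hypotheses of Theorem \ref{mainthm}, every lift $\sigma:\Gamma_S\to\hG(\cO)$ of $\bs$ is the parameter of a globally generic cusp form, and
$$\lambda(e_\sigma P_S)\,L^S(1,\ad\sigma)\in\cO^\times.$$
If $C$ is the center of $\hG$, then $L^S(1,\ad\sigma)$ generates the congruence ideal of $\TT_S$ at $\sigma$.
\end{cor}

\subsection{Outline}
Section \ref{families} relates deformation rings to invariant theory and to adjoint $L$-values.

Section \ref{excursion} defines the automorphic objects and constructs a surjection $R_S^C\to\TT_S$.

Section \ref{eigensheaves} recalls the geometric Langlands theorem and proves a purity statement for eigensheaves.

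Section \ref{adjoint} computes the Whittaker coefficient of a spectral component of the unramified Poincar\'e series.

Section \ref{euler} shows that raising the level at $v$ removes the Euler factor at $v$ from this formula.

Section \ref{proofmain} combines Lemma \ref{cotangent} and Proposition \ref{levelS} to deduce Theorem \ref{mainthm}.

\section{Families of parameters}\label{families}
We fix an isomorphism $\Ql\cong\mathbb C$, and take $q^{1/2}$ to be positive. Weights, unitarity and complex conjugation refer to this isomorphism, and $\Fr$ denotes geometric Frobenius. The assertions of Theorem \ref{mainthm} may be checked after a finite extension of $E$, so we enlarge $E$ when convenient.

\begin{lemma}\label{verygood}
If $\ell$ is very good for $\hG$, then condition (a) of Definition \ref{nonEis} implies (b) and (c).
\end{lemma}
\begin{proof}
Put $\Delta=\bs(\overline\Gamma_\emptyset)$. Its centralizer is finite by \cite[\S16]{Ri} and smooth by \cite[Theorem 1.2]{BMRT}, so $\hg_k^\Delta=0$. In very good characteristic $\hg_k$ is self-dual, which gives (b). A Springer isomorphism would carry an element of order $\ell$ in $C$ to a nonzero element of $\hg_{\overline k}^\Delta$, which gives (c).
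\end{proof}

By (b), the continuous lifts $\Gamma_S\to\hG(\Lambda)$ of $\bs$, up to conjugation by the kernel of $\hG(\Lambda)\to\hG(k)$, are classified by a complete Noetherian local $\cO$-algebra $R_S$ (cf.\ \cite[\S5]{BHKT}).

Let $\cB_S$ be the commutative $\cO$-algebra freely generated by one copy of the algebra $\cO[\hG^n]^{\hG}$ of conjugation invariants for each $n$ and each $\gamma\in W_S^n$. We write $[f,\gamma]$ for the element given by $f$ in the copy indexed by $\gamma$. A homomorphism $\sigma:W_S\to\hG(\Lambda)$ defines
$$\chi_\sigma:\cB_S\to\Lambda,\qquad [f,\gamma]\mapsto f(\sigma(\gamma_1),\dots,\sigma(\gamma_n)).$$
Put $\fm=\ker\chi_{\bs}$. The universal deformation gives a map $\cB_S\to R_S^C$.

\begin{lemma}\label{invariants}
\begin{enumerate}
\item There is an element $[f,\gamma]\notin\fm$ such that $f$ vanishes on $\widehat M^n$ for every proper Levi subgroup $\widehat M$ of $\hG$.
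\item The image of $\cB_S$ is dense in $R_S^C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every deformation factors through an extension of $\bs(\Gamma_S)$ by the maximal pro-$\ell$ quotient of $\ker\bs$. This quotient is finitely generated since $\ell\neq p$. Choose $\gamma\in W_S^n$ topologically generating the extension, and put $x=\bs(\gamma)\in\hG^n(k)$.

Let $Y\subset\hG^n_\cO$ be the set of tuples lying in a common proper parabolic subgroup. It is closed because flag varieties are proper. The geometric points outside $Y$, among them $x$, have closed orbits and finite stabilizers \cite[\S16]{Ri}. Invariants separate disjoint closed invariant subsets \cite{Se}, so some $f\in\cO[\hG^n]^{\hG}$ vanishes on $Y$ but not at $x$. This proves (1).

Let $U\subset\hG^n_\cO$ be the affine open set where $f$ is invertible. The stabilizers on $U$ are finite, so $\Spec\cO[U]^{\hG}$ is a coarse moduli space for $[U/\hG]$ \cite[Theorems 8.3.2, 9.1.4]{Al}. By (b) this stack is Deligne--Mumford near $x$, with automorphism group $C$ at $x$. Its complete local ring there is the deformation ring $D$ of $x$, viewed as a representation of the free group on $n$ letters. The complete local ring of the coarse space is therefore $D^C$ \cite[Lemma 2.2.3]{AV}, and $\cO[\hG^n]^{\hG}$ has dense image in $D^C$. By the choice of $\gamma$, the $C$-equivariant map $D\to R_S$ is injective on tangent spaces, hence surjective. By (c), $D^C\to R_S^C$ is surjective too.
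\end{proof}

For a lift $\sigma:\Gamma_S\to\hG(\cO)$, let $L^S(1,\ad\sigma)$ be the value at $t=q^{-1}$ of the rational function $\prod_{v\notin S}\det(1-t^{\deg v}\sigma(\Fr_v)\mid\hg_E)^{-1}$.

\begin{lemma}\label{cotangent}
Let $\sigma:\Gamma_S\to\hG(\cO)$ lift $\bs$, and let $\fp$ be the kernel of the corresponding map $R_S\to\cO$. Then $\sigma$ is geometrically irreducible and is pure of weight zero in every representation of $\hG$. Moreover $L^S(1,\ad\sigma)$ is finite and nonzero, and
$$\len_\cO(\fp/\fp^2)=\val L^S(1,\ad\sigma).$$
\end{lemma}
\begin{proof}
A proper parabolic subgroup containing $\sigma(\overline\Gamma_S)$ would specialize to one containing $\bs(\overline\Gamma_S)$. So the geometric monodromy group is irreducible, hence reductive with finite centralizer, and it has finite index in its normalizer. Its identity component is semisimple \cite[1.3.9]{De1}, so the same is true of the arithmetic monodromy group. Thus in any representation of $\hG$ the constituents of $\sigma$ have determinants of finite order, and they are pure of weight zero by \cite{LLaf}.

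Let $X_S=(X-S)_{\overline\FF_q}$. By (b), $H^i(X_S,\hg_k)=0$ for $i\ne1$. Hence $H=H^1(X_S,\hg_\cO)$ is free, and $\hg\otimes E/\cO$ has cohomology $H\otimes E/\cO$ in degree one and none elsewhere. Therefore
$$\Hom_\cO(\fp/\fp^2,E/\cO)=H^1(\Gamma_S,\hg\otimes E/\cO)=(H\otimes E/\cO)^{\Fr}.$$
The weights of $H$ are at least $1$ \cite{De1}, so this module has finite length $\val\det(1-\Fr^{-1}\mid H)$. Finally, by the trace formula and Poincar\'e duality,
\begin{equation}\label{Lvalue}
L^S(1,\ad\sigma)=\det\big(1-q^{-1}\Fr\mid H^1_c(X_S,\hg_E)\big)=\det(1-\Fr^{-1}\mid H).\qedhere
\end{equation}
\end{proof}

\section{Excursion operators}\label{excursion}
Fix a pinning of $G$, with Borel subgroup $B=TN$, and let $2\rho^\vee$ be the sum of the positive coroots. The canonical class of a curve over a finite field is divisible by two, so we may choose a nonzero rational $1$-form with even divisor. Together with a nontrivial additive character of $\FF_q$ and the pinning, it defines a generic character $\psi:N(K)\backslash N(\bA)\to\cO^\times$.

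Let $v$ be a place, with residue field $\kappa_v$ of order $q_v$ and uniformizer $\varpi_v$. Conjugating $G(\cO_{K_v})$ by a power of $2\rho^\vee(\varpi_v)$, we get a hyperspecial subgroup $\cK_v$ with respect to which $\psi$ has conductor zero on every simple root group. Let $\cK_v'$ be the conjugate of $\cK_v$ by the element $\rho^\vee(\varpi_v)^{-1}$ of the adjoint group. The restriction of $\psi$ to $N(K_v)\cap\cK'_v$ is inflated from a generic character of $N(\kappa_v)$. We inflate this character to the preimage $J_v\subset\cK_v'$ of $N(\kappa_v)$, and still call it $\psi$. Note that $J_v$ is a pro-$p$ group. Put
$$\cK^S=\prod_{v\notin S}\cK_v,\qquad J_S=\cK^S\times\prod_{v\in S}J_v,\qquad G_S=\prod_{v\in S}G(K_v),$$
and extend $\psi$ to $J_S$ trivially on $\cK^S$.

Let $\cA_S$ be the module of compactly supported, locally constant, $\cO$-valued functions on $G(K)\backslash G(\bA)/\cK^S$. Let $\cM_S$ be the direct summand on which $J_S$ acts by $\psi$. Writing $\ind$ for compact induction, define, for $\xi\in\ind_{N(\bA)}^{G(\bA)}\psi$ and $\phi\in\cA_S$,
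$$P_\xi(g)=\sum_{\delta\in N(K)\backslash G(K)}\xi(\delta g),\qquad\lambda(\phi)=\int_{N(K)\backslash N(\bA)}\phi(n)\psi(n)^{-1}dn.$$
Here $dn$ is the invariant probability measure. It takes values in $\ZZ[1/p]$ on compact open sets, so $\lambda(\cA_S)\subset\cO$. We put $P_S=P_\xi$, where $\xi$ is supported on $N(\bA)J_S$ and $\xi(nj)=\psi(n)\psi(j)$. Then $P_S\in\cM_S$.

The following theorem collects results of V.~Lafforgue \cite{VLaf}. The extension to all compactly supported functions, with integral coefficients, and the compatibility with constant terms are due to Xue \cite{Xu1,Xu2,Xu3}. The last sentence of (3) is due to Lafforgue--Zhu \cite{LZ}, and (4) to Genestier--Lafforgue \cite{GL} (see also \cite[I.9.6]{FS} and \cite{LH}).

\begin{thm}\label{lafforgue}
The algebra $\cB_S$ acts on $\cA_S$, with the following properties.
\begin{enumerate}
\item The action commutes with $G_S$ and is compatible with enlarging $S$. For $v\notin S$, the elements $[f,\Fr_v]$ act by the spherical Hecke operators at $v$.
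\item If $f$ vanishes on $\widehat M^n$, then $[f,\gamma]\phi$ has zero constant term along parabolic subgroups with Levi factor $M$.
\item The cusp forms of a fixed level form a $\cB_S$-submodule that is finite over $\cO$. Every $\Ql$-valued eigencharacter on it is $\chi_\sigma$ for a continuous semisimple $\sigma:\Gamma_S\to\hG(\Ql)$, unique up to conjugacy. If $\sigma$ is irreducible, the generalized eigenspace of $\chi_\sigma$ is its eigenspace.
\item Irreducible representations of reductive groups over local function fields have semisimple parameters. These are compatible with class field theory, parabolic induction, and pullback to the simply connected cover. If a cuspidal representation has parameter $\sigma$, its component at $v$ has parameter $(\sigma|_{W_{K_v}})^{ss}$.
\end{enumerate}
\end{thm}

An \emph{eigenform with parameter $\sigma$} is an eigenvector for $\cB_S$ with character $\chi_\sigma$.

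\begin{prop}\label{surjection}
Some element of $\cB_S$ acts on $\cM_S$ as an idempotent whose image consists of cusp forms and maps isomorphically to $\cM_{S,\fm}$. The image $\TT_S$ of $\cB_S$ in $\End(\cM_{S,\fm})$ is reduced, and finite flat over $\cO$. Its characters come from lifts of $\bs$, and there is a surjection of $\cB_S$-algebras $R_S^C\to\TT_S$.
\end{prop}
\begin{proof}
Let $t$ be the element of Lemma \ref{invariants}(1). By Theorem \ref{lafforgue}(2), $t$ maps $\cM_S$ into the cusp forms. On cusp forms $\cB_S$ acts through a finite $\cO$-algebra, and $t$ is a unit in its local factor at $\fm$. Choose $t'\in\cB_S$ mapping to $t^{-1}$ in that factor and to zero in the others. Then $t't$ is the required idempotent.

Let $\chi_\sigma$ be a character of $\TT_S$. We may conjugate $\sigma$ into $\hG(\overline\ZZ_\ell)$, and the semisimplification of its reduction is then conjugate to $\bs$ \cite[\S4]{BHKT}. As $\bs$ is irreducible, a conjugate of $\sigma$ lifts $\bs$, and $\sigma$ is irreducible by Lemma \ref{cotangent}. By Theorem \ref{lafforgue}(3), $\TT_S$ is the image of $\cB_S$ in a finite product $\prod_\sigma\Ql$. This map factors through $R_S^C$ and has closed image, so Lemma \ref{invariants}(2) finishes the proof.
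\end{proof}

The same argument applies at any level. So if $\sigma:\Gamma_S\to\hG(\cO)$ lifts $\bs$, there is a projection $e_\sigma$ of $\cA_S\otimes\Ql$ onto the eigenforms with parameter $\sigma$, given at each level by an element of $\cB_S\otimes\Ql$. It commutes with $G_S$, is compatible with enlarging $S$, and has cuspidal image.

\section{Hecke eigensheaves}\label{eigensheaves}
In this section and the next, coefficients are in $\Ql$ and $S=\emptyset$. Let $\LS$ be the stack of $\hG$-local systems with restricted variation on $\overline X=X_{\overline\FF_q}$ \cite{AGK1}. Its connected components are indexed by semisimple local systems. Let $\Poinc$ be the vacuum Poincar\'e sheaf, the direct image with compact supports of the Artin--Schreier sheaf on the twisted stack of $N$-bundles. Write $a\doteq b$ if $a=\pm q^{m/2}b$ for some integer $m$. The trace function $t_{\Poinc}$ satisfies $t_{\Poinc}\doteq P_\emptyset$.

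\begin{thm}[\cite{AGK1,AGK2,GR}; see also {\cite[Introduction]{GLR}}]\label{GLC}
There is a union $\LS'$ of connected components of $\LS$ and an equivalence
$$\mathbb L:\Shv_{\mathrm{Nilp}}(\Bun_G)\to\IndCoh_{\mathrm{Nilp}}(\LS')$$
with the following properties.
\begin{enumerate}
\item $\mathbb L$ is compatible with Frobenius, acting by transport of structure. It carries the Hecke functor $H_{V,x}$ to tensor product with the vector bundle whose fiber at $\sigma$ is the stalk at $x$ of $V\circ\sigma$.
\item $\RHom(\Poinc,\cF)=\Gamma^{\IndCoh}(\LS',\mathbb L\cF)$.
\item Compact objects of $\Shv_{\mathrm{Nilp}}(\Bun_G)$ are compact in $\Shv(\Bun_G)$. In particular they are extensions by zero of constructible complexes on quasi-compact open substacks.
\item Taking the trace of Frobenius gives an isomorphism
$$\cM_\emptyset\otimes\Ql\cong\operatorname{Tr}\big(\Fr,\IndCoh_{\mathrm{Nilp}}(\LS')\big)=\Gamma\big((\LS')^{\Fr},\omega\big).$$
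It is compatible with excursion operators, and sends the trace function $t_\cF$ of a compact Weil sheaf to the class of $\mathbb L\cF$.
\end{enumerate}
\end{thm}

Thus $\cM_\emptyset\otimes\Ql=\bigoplus_\cZ V_\cZ$, where $\cZ$ runs over the Frobenius-stable components of $\LS'$. On $V_\cZ$ the algebra $\cB_\emptyset$ acts through the ring of functions on $\cZ^{\Fr}$, whose maximal ideals correspond to the semisimple Weil local systems in $\cZ$ \cite[\S24]{AGK1}.

Suppose now that $\cZ\subset\LS'$ is a Frobenius-stable component indexed by an \emph{irreducible} local system $\sigma_0$. Let $A$ be the finite group of automorphisms of $\sigma_0$, and put $\mathsf T=H^1(\overline X,\ad\sigma_0)$. Then $\cZ=[\Spf D/A]$, where $D$ is a power series ring with maximal ideal $\fn$ and tangent space $\mathsf T$. As in Lemma \ref{cotangent}, any Weil structure makes $\sigma_0$ pure of weight zero, so $\mathsf T$ is pure of weight one.

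The category $\IndCoh_{\mathrm{Nilp}}(\cZ)$ is the derived category of $A$-equivariant $D$-modules with $\fn$-power torsion cohomology. An irreducible representation $\rho$ of $A$, with $\fn$ acting by zero, is a compact object of it. Let $\cF_\rho$ be the corresponding sheaf. By the Koszul resolution and Theorem \ref{GLC}(2),
\begin{equation}\label{ext}
\Ext^i(\cF_\rho,\cF_{\rho'})=\big(\textstyle\bigwedge^i\mathsf T\otimes\Hom(\rho,\rho')\big)^A,\qquad\RHom(\Poinc,\cF_\rho)=\rho^A.
\end{equation}

Every quasi-compact open $\cU\subset\Bun_G$ defined over $\FF_q$ is the quotient of a scheme by a connected affine group. Hence a geometrically simple perverse Weil sheaf on $\cU$ is pure of weight zero after a twist \cite{LLaf,De2}. We use the theory of weights and the decomposition theorem \cite{BBD} on such stacks, as in \cite{Su1,Su2}.

\begin{lemma}\label{pure}
On every sufficiently large quasi-compact open $\cU$, the sheaf $\cF_\rho$ is a shift of a simple perverse sheaf.
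\end{lemma}
\begin{proof}
Write $\cF_{\mathbf 1}=j_!\cF'$, with $j$ the inclusion of a quasi-compact open substack defined over $\FF_q$. Let $\cG$ be the intermediate extension of a simple quotient of the top perverse cohomology sheaf of $\cF'$. It is a quotient of the top perverse cohomology sheaf of $\cF_{\mathbf 1}$, so it has nilpotent singular support. It is indecomposable and receives a nonzero map from a shift of $\cF_{\mathbf 1}$, so $Q=\mathbb L\cG$ is supported on $\cZ$. Frobenius fixes $\cF_{\mathbf 1}$ and permutes the finitely many choices of $\cG$. After a finite extension of $\FF_q$ we may therefore assume that $\cG$ is a pure Weil sheaf of weight zero, and that $X$ has a rational point $x$.

Choose a representation $V$ of $\hG$ whose restriction to $A$ contains the regular representation. Let $\cV\cong V\otimes D$ be the corresponding vector bundle on $\cZ$. The algebra $\End(\cV)$ acts Frobenius-equivariantly on $H_{V,x}\cG$. Its ideal $I$ of endomorphisms that vanish modulo $\fn$ has a filtration with graded pieces $(\End V\otimes\fn^i/\fn^{i+1})^A$, of weight $-i$, for $i\ge1$. On the other hand $H_{V,x}\cG$ is pure, so for every $\cU$ the algebra $\End(H_{V,x}\cG|_\cU)$ is finite-dimensional with weights $\ge0$. A map from $\End(\cV)$ to a finite-dimensional algebra kills a power of the maximal ideal of $D^A$, hence a step of the filtration. So $I$ acts by zero on every $\cU$. There is no $\lim^1$ term, since all $\Ext$ groups on $\cU$ are finite-dimensional. Thus $I$ acts by zero on $H_{V,x}\cG$.

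Let $\Res$ forget the action of $A$, and let $\Ind$ be its adjoint. The bundle $\Ind D$ is a summand of $\cV$, and $\Ind D\otimes Q=\Ind\Res Q$. It follows that every element of $\fn$ acts on $\Res Q$ by the zero morphism. Taking cones of a system of parameters one at a time shows that $\Res Q$ is a summand of $\Res Q\otimes^L_DD/\fn$, which is a sum of shifts of $D/\fn$. As $Q$ is a summand of $\Ind\Res Q$, it is a summand of a sum of shifts of representations of $A$. Any irreducible summand of the cohomology of $Q$ therefore splits off from $Q$. Since $Q$ is indecomposable, it is a shift of an irreducible representation of $A$.

Every $\rho$ occurs in $V\otimes Q$ up to shift. So a shift of $\cF_\rho$ is a summand of the pure complex $H_{V,x}\cG$. On large $\cU$ it has only scalar endomorphisms, and the decomposition theorem gives the lemma.
\end{proof}

If Frobenius fixes the class of $\rho$, we give $\cF_\rho$ a Weil structure for which this perverse sheaf has weight zero, and write $f_\rho$ for its trace function. Put
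$$\langle\phi,\phi'\rangle=\sum_{y\in\Bun_G(\FF_q)}\frac{\phi(y)\overline{\phi'(y)}}{\#\operatorname{Aut}(y)}.$$
Unfolding the Poincar\'e series gives $\lambda(\phi)\doteq\langle\phi,P_\emptyset\rangle$.

\begin{lemma}\label{pairing}
Let $\cF$ be a Weil sheaf extended by zero from a constructible complex on a quasi-compact open substack, with $\RHom(\cF,\cF_\rho)$ finite-dimensional. Then
$$\langle t_\cF,f_\rho\rangle=\tr\big(\Fr^{-1}\mid\RHom(\cF,\cF_\rho)\big).$$
\end{lemma}
\begin{proof}
For large $\cU$, the complex $\RHom(\cF,\cF_\rho)$ is dual to $R\Gamma_c(\cU,\cF\otimes\mathbb D\cF_\rho)$. For a perverse sheaf pure of weight zero, Verdier duality conjugates the trace function (Gabber; see \cite[Lemma 1.8.1]{Ka}). Now apply the trace formula on $\cU$ \cite{Su1}.
\end{proof}

\section{The adjoint $L$-value}\label{adjoint}

\begin{prop}\label{levelone}
Let $\sigma:\Gamma_\emptyset\to\hG(\cO)$ be a lift of $\bs$ that is the parameter of a nonzero eigenform in $\cM_\emptyset\otimes\Ql$, and let $C_\sigma$ be its centralizer in $\hG(\Ql)$. The eigenforms with parameter $\sigma$ form a line, and
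$$\lambda(e_\sigma P_\emptyset)\doteq\frac1{\#C_\sigma\cdot L^\emptyset(1,\ad\sigma)}.$$
\end{prop}
\begin{proof}
We first describe $V_\cZ$ for any component $\cZ$ as in Section \ref{eigensheaves}, indexed by an irreducible $\sigma_0$. Let $\Sigma$ be the set of Weil structures on $\sigma_0$. It is an $A$-torsor, and the orbits of $A$ acting by conjugation are the isomorphism classes of Weil local systems in $\cZ$. Each $s\in\Sigma$ acts on $\mathsf T$, and acts on $\rho$ whenever $\cF_\rho$ has been given a Weil structure. Put
$$d(s)=\det(1-s^{-1}\mid\mathsf T).$$
This is nonzero since $\mathsf T$ has weight one. So the inclusion $BA\to\cZ$ is an isomorphism on Frobenius fixed points, and induces an isomorphism $\operatorname{Tr}(\Fr,\operatorname{Rep}A)\cong V_\cZ$. In other words, $V_\cZ$ is the space of conjugation-invariant functions on $\Sigma$, with $\cB_\emptyset$ acting at $s$ through the character of the corresponding Weil local system. The $f_\rho$ are the twisted characters $s\mapsto\tr(s\mid\rho)$, and they form a basis. By \eqref{ext} and Lemma \ref{pairing}, for $\phi=f_{\rho'}$ and hence for all $\phi\in V_\cZ$,
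\begin{equation}\label{gram}
\langle\phi,f_\rho\rangle=\frac1{\#A}\sum_{s\in\Sigma}\phi(s)\tr(s^{-1}\mid\rho)\,d(s).
\end{equation}

Now let $\cZ$ be the component of $\sigma$. It lies in $\LS'$ because $\sigma$ occurs in $\cM_\emptyset\otimes\Ql$. The projection $e_\sigma$ kills the other summands $V_{\cZ'}$, and on $V_\cZ$ it is multiplication by the characteristic function of the orbit of $\sigma$. This proves the first assertion.

We claim that $V_\cZ$ is orthogonal to $V_{\cZ'}$ for $\cZ'\ne\cZ$. Suppose that an eigenform $\phi\in V_\cZ$, with parameter $\sigma_1$, is not orthogonal to $V_{\cZ'}$. Hecke operators are normal, so $\langle\,\cdot\,,\phi\rangle$ is a Hecke eigenfunctional with the eigenvalues of $\sigma_1$. Hence some semisimple Weil local system $\sigma_2$ in $\cZ'$ has the same Satake parameters as $\sigma_1$. By Chebotarev's theorem $\ad\sigma_2\cong\ad\sigma_1$. So $\ad\sigma_2$ has no geometric invariants, and $\sigma_2$ is geometrically irreducible. By the first paragraph, $V_{\cZ'}$ is spanned by trace functions of compact objects supported on $\cZ'$. These have no morphisms, in any degree, to the $\cF_\rho$. Lemma \ref{pairing} gives a contradiction, which proves the claim.

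Put $P=t_{\Poinc}$ and $a=\langle P,f_{\mathbf 1}\rangle$. By \eqref{ext} and Lemma \ref{pairing}, $\langle P,f_\rho\rangle=0$ for $\rho\neq\mathbf 1$, and $\pm a^{-1}$ is the eigenvalue of Frobenius on the line $\RHom(\Poinc,\cF_{\mathbf 1})$. Both sheaves are mixed with integer weights, so $a\overline a\doteq1$. The function $f_{\mathbf 1}$ on $\Sigma$ is a nonzero constant $c$, and for $\rho\ne\mathbf 1$ the functions $\tr(s^{\pm1}\mid\rho)$ have sum zero. By the claim and \eqref{gram}, the component of $P$ in $V_\cZ$ is therefore the function $s\mapsto ac/d(s)$. Checking on the basis $f_\rho$, we also have
$$\langle\phi,P\rangle=\frac{\overline a}{c\cdot\#A}\sum_{s\in\Sigma}\phi(s)\qquad\text{for }\phi\in V_\cZ.$$
The orbit of $\sigma$ has $\#A/\#C_\sigma$ elements, and on it $d(s)=L^\emptyset(1,\ad\sigma)$ by \eqref{Lvalue}. Hence $\langle e_\sigma P,P\rangle=a\overline a/(\#C_\sigma\cdot L^\emptyset(1,\ad\sigma))$.
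\end{proof}

\section{Removing Euler factors}\label{euler}
In this section we extend the formula of Proposition \ref{levelone} to $P_S$.

\begin{prop}\label{levelS}
Let $\sigma$ be as in Proposition \ref{levelone}. For every finite set $S$ of places,
$$\lambda(e_\sigma P_S)\doteq\frac1{\#C_\sigma\cdot L^S(1,\ad\sigma)}.$$
\end{prop}

The proof needs two local lemmas. Fix $v$, put $F=K_v$, and omit $v$ from $\cK_v$, $\cK_v'$, $J_v$ and $\kappa_v$. Let $\chi$ be an unramified character of $T(F)$ with the Satake parameter of $\sigma$ at $v$. It is unitary by Lemma \ref{cotangent}. Let $I(\chi)$ be the normalized principal series. Choose a representative $w_0\in\cK$ of the longest Weyl element, and give $N(F)\cap\cK$ volume one. The invariant norm and the Jacquet functional on $I(\chi)$ are
$$\|\phi\|^2=\int_{N(F)}|\phi(w_0n)|^2dn,\qquad\Omega(\phi)=\int_{N(F)}\phi(w_0n)\psi(n)^{-1}dn,$$
the second integral being a principal value. By \cite{CS}, $\Omega$ spans the space of Whittaker functionals, and on the spherical vector with $\phi_\cK(1)=1$ we have
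\begin{equation}\label{CSformula}
\Omega(\phi_\cK)=\prod_{\alpha>0}\big(1-q_v^{-1}\chi(\alpha^\vee(\varpi_v))\big)\neq0.
\end{equation}
So $I(\chi)$ has a unique $\psi$-generic irreducible summand $\pi_v$, and this is also its $\cK$-spherical summand. The space $\Hom_{G(F)}(\ind_{N(F)}^{G(F)}\psi,\pi_v)$ is a line, spanned by the map $\beta$ defined by
$$\langle\phi,\beta\xi\rangle=\int_{N(F)\backslash G(F)}\Omega(g\phi)\overline{\xi(g)}\,dg\qquad\text{for }\phi\in I(\chi).$$
For $H\in\{\cK,J\}$, let $\xi_H\in\ind_{N(F)}^{G(F)}\psi$ be the function supported on $N(F)H$ with $\xi_H(1)=1$ on which $H$ acts trivially if $H=\cK$, and by $\psi$ if $H=J$.

\begin{lemma}\label{localratio}
We have
$$\frac{\Omega(\beta\xi_J)}{\Omega(\beta\xi_\cK)}=q_v^{-\dim B}\det\big(1-q_v^{-1}\sigma(\Fr_v)\mid\hg_E\big)^{-1}.$$
\end{lemma}
\begin{proof}
The vectors of $I(\chi)$ fixed by the first congruence subgroup of $\cK'$ form the representation $\Ind_{B(\kappa)}^{G(\kappa)}1$. So the $(J,\psi)$-eigenvectors form a line, spanned by a function $\phi_J$ supported on $B(F)w_0(J\cap N(F))$. For either choice of $H$, the vector $\beta\xi_H$ is a multiple of $\phi_H$, and the definition of $\beta$ gives
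$$\Omega(\beta\xi_H)=\frac{\vol H}{\vol(H\cap N(F))}\cdot\frac{|\Omega(\phi_H)|^2}{\|\phi_H\|^2}.$$
From the support of $\phi_J$ we get $|\Omega(\phi_J)|^2/\|\phi_J\|^2=\vol(J\cap N(F))$, so $\Omega(\beta\xi_J)=\vol J$. Put $b=\#(G/B)(\kappa)$. Then $\|\phi_\cK\|^2=bq_v^{-\dim N}$, and $\vol\cK=\vol\cK'=b(q_v-1)^{\dim T}\vol J$. By \eqref{CSformula} and the unitarity of $\chi$,
$$\frac{\Omega(\beta\xi_\cK)}{\Omega(\beta\xi_J)}=q_v^{\dim N}(q_v-1)^{\dim T}\prod_{\alpha}\big(1-q_v^{-1}\chi(\alpha^\vee(\varpi_v))\big),$$
where $\alpha$ runs over all roots. This is the reciprocal of the stated value.
\end{proof}

The second lemma ensures that no other representation contributes. Its proof adapts the globalization argument of Gan, Harris and Sawin \cite{GHS}, in a form that needs no assumption on $q_v$.

\begin{lemma}\label{noother}
Let $\pi$ be an irreducible representation of $G(F)$ with a nonzero $(J,\psi)$-eigenvector and with the same semisimple parameter as $\pi_v$. Then $\pi$ is a summand of $I(\chi)$.
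\end{lemma}
\begin{proof}
The restriction of $\pi$ to $\cK'$ contains an irreducible representation of $G(\kappa)$. Let $(M(\kappa),\tau_0)$ be its cuspidal support. By \cite[Theorem 6.11]{MP}, the supercuspidal support of $\pi$ is a representation of $M(F)$ containing $\tau_0$. By Theorem \ref{lafforgue}(4) its parameter is unramified and pure of weight zero. If $M=T$, it is a Weyl conjugate of $\chi$ and we are done.

Suppose $M\neq T$, and pull back to the simply connected cover $H$ of the derived group of $M$. We obtain a cuspidal representation $\tau_1$ of $H(\kappa)$ such that the irreducible supercuspidal representation $\tau=\ind_{H(\cO_F)}^{H(F)}\tau_1$ has unramified parameter, pure of weight zero. We show that this is impossible.

Identify $F$ with the completion of $\kappa(\mathbb P^1)$ at $0$. Let $B_H\supset N_H$ be a Borel subgroup of $H$ and its unipotent radical. Consider automorphic functions for $H$ over $\mathbb P^1$ that are $\tau_1$-isotypic at $0$, of pro-$p$ Iwahori level at $1$, of Iwahori level at $\infty$, and unramified elsewhere. Those supported on the trivial bundle are the $\tau_1$-isotypic functions on
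$$H(\kappa)\backslash\big(H(\kappa)\times(H/N_H)(\kappa)\times(H/B_H)(\kappa)\big).$$
There are nonzero ones, because $H(\kappa)$ has a free orbit on the product of the last two factors. They are cuspidal since $\tau$ is supercuspidal. So there is a cuspidal representation $\Pi$ with $\Pi_0=\tau$ that has vectors of these levels. Let $\varphi$ be a global parameter of $\Pi$.

By Theorem \ref{lafforgue}(4), $\varphi$ is tame at $1$, and inertia acts unipotently at $0$ and at $\infty$. Each irreducible constituent of $\varphi$ in a faithful representation is pure, and all its Frobenius eigenvalues at $0$ have weight zero. By \cite[1.8.4]{De1}, $\varphi$ is unramified at $0$. The tame geometric fundamental group of $\mathbb P^1-\{1,\infty\}$ is generated by inertia at $\infty$, so the geometric monodromy of $\varphi$ is unipotent. As $\varphi$ is semisimple, this monodromy is trivial. Hence Frobenius at $\infty$ also has weight zero, and $\Pi_\infty$ is a summand of a unitary unramified principal series. Such a principal series extends to an irreducible one of the adjoint group \cite{Ke}, which therefore permutes its summands transitively. So $\Pi_\infty$ has a vector fixed by some hyperspecial subgroup.

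But with hyperspecial level at $\infty$, and the same conditions elsewhere, there are no nonzero functions. Indeed, a point of the double coset space determines an $H^{\mathrm{ad}}$-bundle on $\mathbb P^1$, which comes from a cocharacter $\mu$. Consider the sections of the associated form of $H$ that preserve the level structure at $1$. If $\mu=0$, their values at $0$ include a conjugate of $N_H(\kappa)$. If $\mu\ne0$, each root group with $\langle\alpha,\mu\rangle>0$ is a line bundle of positive degree, and so has sections vanishing at $1$ with any given value at $0$. In both cases the values at $0$ include the unipotent radical of a proper parabolic subgroup of $H(\kappa)$, and this has no fixed vectors in $\tau_1$ or its dual. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{levelS}]
Fix the spherical test function outside $S$, and consider the $G_S$-equivariant map
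$$\bigotimes_{v\in S}\ind_{N(K_v)}^{G(K_v)}\psi\longrightarrow e_\sigma(\cA_S\otimes\Ql),\qquad\xi\mapsto e_\sigma P_\xi.$$
It sends $\otimes\,\xi_{J_v}$ to $e_\sigma P_S$, and $\otimes\,\xi_{\cK_v}$ to $e_\sigma P_\emptyset$. The target consists of cusp forms, so it is a sum of irreducible unitary representations, and those in the image are $\psi$-generic. By Theorem \ref{lafforgue}(4) and Lemma \ref{noother}, $e_\sigma P_S$ lies in the isotypic component of $\bigotimes_{v\in S}\pi_v$. So does the spherical vector $e_\sigma P_\emptyset$.

Compose our map with the projection to this component and then with $\lambda$. By uniqueness of $\beta$ and $\Omega$, the result is a scalar multiple of $\bigotimes_{v\in S}\Omega\circ\beta$. Lemma \ref{localratio} now gives
$$\lambda(e_\sigma P_S)\doteq\lambda(e_\sigma P_\emptyset)\prod_{v\in S}\det\big(1-q_v^{-1}\sigma(\Fr_v)\mid\hg_E\big)^{-1},$$
and we conclude by Proposition \ref{levelone}.
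\end{proof}

\section{Proof of main theorem}\label{proofmain}
We use the numerical criterion of Wiles and Lenstra in the following form. Call a linear form $\theta$ on a finite flat $\cO$-algebra \emph{perfect} if the pairing $(r,r')\mapsto\theta(rr')$ is perfect.

\begin{lemma}\label{criterion}
Let $R\to R'\xrightarrow{\,y\,}\cO$ be surjections of complete Noetherian local $\cO$-algebras, with $R'$ finite flat. Let $\fp$ be the kernel of the composite, and suppose that $\fp/\fp^2$ has finite length. Let $e_y\in R'[1/\ell]$ be the idempotent of the factor $E$ given by $y$. Let $\eta$ generate the congruence ideal $\{c\in\cO:ce_y\in R'\}$, and let $\theta:R'\to\cO$ be $\cO$-linear.
\begin{enumerate}
\item If $\theta$ is perfect, then $\val\theta(e_y)=-\val\eta$.
\item If $\val\theta(e_y)\le-\len(\fp/\fp^2)$, then $R=R'$ is a complete intersection and $\theta$ is perfect.
\end{enumerate}
\end{lemma}
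\begin{proof}
A perfect form identifies $R'$ with $\Hom_\cO(R',\cO)$. The submodules killed by $\fp$ on the two sides are $\cO\eta e_y$ and $\cO y$. So $r\mapsto\theta(\eta e_yr)$ is a unit multiple of $y$, and taking $r=1$ proves (1).

The numerical criterion \cite[Criterion I]{dSRS} says that $\len(\fp/\fp^2)\ge\val\eta$, with equality if and only if $R=R'$ is a complete intersection. Since $\theta(\eta e_y)\in\cO$, the hypothesis of (2) gives
$$\val\eta\ge-\val\theta(e_y)\ge\len(\fp/\fp^2).$$
So equality holds throughout, and $R=R'$ is a complete intersection. In particular $R$ is Gorenstein, so $\theta(r)=\theta_0(ur)$ for a perfect form $\theta_0$ and some $u\in R$. Then $\theta(e_y)=y(u)\theta_0(e_y)$, and (1) shows that $y(u)$ is a unit. As $R$ is local, $u$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Since $\cM_{\emptyset,\fm}\ne0$, Proposition \ref{surjection} provides, after enlarging $E$, a lift $\sigma:\Gamma_\emptyset\to\hG(\cO)$ as in Proposition \ref{levelone}. Let $y:R_S\to\cO$ be the corresponding map, with kernel $\fp$. By Proposition \ref{levelS}, $e_\sigma P_S\ne0$, so $\chi_\sigma$ is a character of $\TT_S$. Define
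$$\theta:\TT_S\to\cO,\qquad\theta(t)=\lambda(tP_{S,\fm}).$$
This form is integral because $P_{S,\fm}\in\cM_S$, by Proposition \ref{surjection}.

Let $I$ be the kernel of $R_S^C\to\TT_S$, and let $R'$ be the quotient of $R_S/IR_S$ by its $\ell$-power torsion. Since $R_S$ is finite over $R_S^C$, the ring $R'$ is finite flat over $\cO$, and $y$ factors through it. Averaging over $C$ defines an $R_S^C$-linear map $\av:R_S\to R_S^C$, which induces $\av:R'\to\TT_S$. Put $\widetilde\theta=\theta\circ\av$.

The points of $\Spec R'[1/\ell]$ above $\chi_\sigma$ form the $C$-orbit of $y$. If this orbit has $m$ elements, then $\av(e_y)=e_\sigma/m$, and $m$ is prime to $\ell$. By Proposition \ref{levelS} and Lemma \ref{cotangent},
$$\val\widetilde\theta(e_y)=\val\lambda(e_\sigma P_S)\le-\val L^S(1,\ad\sigma)=-\len(\fp/\fp^2).$$
By Lemma \ref{criterion}, $R_S=R'$ is a finite flat complete intersection. In particular $I=0$, which proves (1).

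The same lemma shows that $\widetilde\theta$ is perfect. The decomposition $R_S=R_S^C\oplus\ker(\av)$ is orthogonal for its pairing, so $\theta$ is perfect. Thus the composite of the $\TT_S$-linear maps
\begin{equation}\label{split}
\TT_S\xrightarrow{\ t\mapsto tP_{S,\fm}\ }\cM_{S,\fm}\xrightarrow{\ \phi\mapsto(t\mapsto\lambda(t\phi))\ }\Hom_\cO(\TT_S,\cO)
\end{equation}
is an isomorphism. This proves (2).

When $S=\emptyset$, the algebra $\TT_\emptyset$ is reduced and each of its eigenspaces is a line, by Proposition \ref{levelone}. So $\cM_{\emptyset,\fm}$ and $\TT_\emptyset$ have the same rank over $\cO$. A complement to $\TT_\emptyset P_{\emptyset,\fm}$ is then torsion-free of rank zero, which proves (3).

A lift to $\Lambda$ defines a homomorphism $z:\TT_S=R_S^C\to\Lambda$. Tensor \eqref{split} with $\Lambda$. In $\Hom_\cO(\TT_S,\Lambda)$, the eigenvectors with character $z$ are the multiples of $z$ itself. The element of $\TT_SP_{S,\fm}\otimes\Lambda$ mapping to $z$ is an eigenform with Whittaker coefficient $1$. Any eigenform in $\cM_S\otimes\Lambda$ with character $z$ is fixed by the idempotent of Proposition \ref{surjection}. When $S=\emptyset$ both maps in \eqref{split} are isomorphisms, so $\lambda$ identifies the module of these eigenforms with $\Lambda$. This proves (4).

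Finally, let $\ell$ be odd and very good for $\hG$. By \cite[Theorem 5.13]{BHKT}, which rests on \cite{Ga}, the ring $R_\emptyset$ is finite flat over $\cO$. So after enlarging $E$ there is an unramified lift $\sigma$ of $\bs$. The full support theorem \cite{OAI} states that $\LS'=\LS$ under our assumptions on $p$. By the description of $V_\cZ$ in Section \ref{adjoint}, $\sigma$ is the parameter of a nonzero eigenform, and hence $\cM_{\emptyset,\fm}\ne0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{modl} and \ref{ramified}]
The first corollary is the case $\Lambda=k$ of the proof of (4). For the second, let $y:R_S\to\cO$ correspond to the given lift, with kernel $\fp$ and congruence ideal $(\eta)$. As $R_S$ is a finite flat complete intersection, the numerical criterion and Lemma \ref{cotangent} give $\val\eta=\len(\fp/\fp^2)=\val L^S(1,\ad\sigma)$. As $\widetilde\theta$ is perfect, Lemma \ref{criterion}(1) gives $\val\lambda(e_\sigma P_S)=\val\widetilde\theta(e_y)=-\val\eta$. In particular the cusp form $e_\sigma P_S$ has nonzero Whittaker coefficient. If $C$ is central, it acts trivially on $R_S$, so $R_S=\TT_S$.
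\end{proof}

\end{document}
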